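# Smooth projective schemes over ℤ of non-negative Kodaira dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$ we construct a smooth projective scheme over $\mathbb Z$ compactifying the moduli space $\mathcal M_{1,n}$. It follows that every non-negative integer is the Kodaira dimension of a smooth projective variety over $\mathbb Q$ with good reduction at all primes. The Galois representation of every level one cusp form occurs in such a variety.

## 1. Introduction

Which smooth projective schemes over $\mathbb Z$ exist? The question goes back to Shafarevich, Grothendieck and Mazur [Ma, pp. 242–243]. The known examples come from flag varieties, toric varieties, Hilbert schemes of rational surfaces and certain Fano varieties. All have Kodaira dimension $-\infty$. Bernasconi, Martin and Patakfalvi [BMP, Introduction] record as open whether there is an example (of positive dimension) with non-negative Kodaira dimension.

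**Previous results.** Abrashkin [Ab] and Fontaine [Fo] proved that the generic fibre of any example has $h^{p,q}=0$ for $p\ne q$ and $p+q\le3$. Schröer [Sc] excluded Enriques surfaces. Chenevier [Ch] conditionally excluded hypersurfaces of degree at least 3 in a large range of dimensions.

The stacks $\overline{\mathcal M}_{g,n}$ are smooth and proper over $\mathbb Z$, but for $g\geq 1$ they are not schemes, and their coarse spaces are in general singular. Smyth [Sm] constructed other compactifications $\overline{\mathcal M}_{1,n}(m)$ over $\mathbb Z[1/6]$ and showed that they are smooth exactly when $m\le5$. See [BDP] for recent work on these spaces. Lekili and Polishchuk [LP] extended the case $m=n-1$ to $\mathbb Z$. Their spaces are smooth only for $n\le6$, and then they are rational.

**Theorem A.** *For every $n\ge5$ there is a smooth projective scheme $X_n$ over $\mathbb Z$, of relative dimension $n$, containing $\mathcal M_{1,n}$ as an open subscheme that is dense in every fibre.*

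Let $M_w$ be the space of complex modular forms of weight $w$ for $\mathrm{SL}_2(\mathbb Z)$.

**Theorem B.**

1. *For $n\ge6$ and $m\ge1$, we have $H^0(X_{n,\mathbb C},\omega^{\otimes m})\cong M_{m(n-11)}$. Hence $X_{11}$ has Kodaira dimension $0$, and $X_n$ has Kodaira dimension $1$ for $n\ge12$. The product $X_{12}^{\,d}$ has Kodaira dimension $d$.*
2. *Deligne's representation attached to the level one cusp forms of weight $n+1$ is a subquotient of $H^n(X_{n,\overline{\mathbb Q}},\mathbb Q_\ell)$.*
3. *There is a polynomial $\Phi$ with $\#X_{11}(\mathbb F_p)=\Phi(p)-\tau(p)$ for all primes $p$, where $\tau$ is Ramanujan's function.*

This answers the question in [BMP]. It also shows that a smooth projective $\mathbb Z$-scheme can have cohomology that is not of Tate type. Standard conjectures predict that 11 is the least dimension in which this can happen [CL]. We do not obtain surfaces or varieties of general type.

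The Kodaira dimension of $\mathcal M_{1,n}$ is due to Bini and Fontanari [BF], and its relation to cusp forms is classical. The new result is the existence of a model that is a projective scheme and is smooth at every prime, including 2 and 3.

**Method.** Seppänen and Tsanov [ST] study a rank one group acting on a flag variety. They describe the unstable locus by the cells attached to those torus-fixed points where the weight has the wrong sign. They control that sign by the length function, and obtain geometric quotients by choosing a linearization off the walls.

We follow this strategy, replacing the flag variety by a tower of curves over the space of Weierstrass equations. The weight at a fixed point is given by an integer called the *level*. Between the walls at levels 4 and 5, the unstable cells on one side contain all singular points of the tower. Those on the other side contain all remaining points with non-trivial stabilizer. The resulting inequalities are Smyth's conditions for 4-stability, but we use no results of [Sm].

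**Conventions.** Points take values in an algebraically closed field $k$ of arbitrary characteristic. For a $\mathbb G_m$-action, a function or section $f$ has *degree* $d$ if $u^*f=u^df$.

## 2. Adding a marked point

We use Knudsen's stabilization [Kn] for Gorenstein curves. At a singular point it is a Kustin–Miller unprojection. The affine version of the resulting tower appears in [LP].

A *family* is a flat projective morphism $C\to S$ of noetherian schemes, with Gorenstein fibres of pure dimension one, together with disjoint sections $p_1,\dots,p_i$ in the smooth locus. Put $D=\sum p_j$.

Let $q$ be an arbitrary section, with ideal $I$. Duality gives $\mathcal Ext^j(I,\mathcal O_C)=0$ for $j>0$ and an exact sequence, compatible with base change,
$$0\to\mathcal O_C\to I^\vee\to q_*q^*\omega_{C/S}^{-1}\to0.\tag{1}$$
The *stabilization at $q$* is
$$c:C'=\operatorname{Proj}\operatorname{Sym}\mathcal K\to C,\qquad \mathcal K=(I^\vee\oplus\mathcal O_C(D))/\mathcal O_C\cdot(1,-1).$$
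The quotients $\mathcal O(D)|_{p_j}$ and $I^\vee/\mathcal O_C$ of $\mathcal K$ define lifts of the $p_j$ and a lift $p_{i+1}$ of $q$. The map $c$ is an isomorphism away from $q$. The construction commutes with base change and with étale localization on $C$.

Locally write $C=\operatorname{Spec}A$ and $D=(f)$, and choose $\phi\in I^\vee$ generating $I^\vee/A$. Then
$$C'=\{aT=f\phi(a)U\ \text{ for all }a\in I\}\subset\mathbf P=\operatorname{Proj}A[T,U].\tag{2}$$
Here $p_{i+1}=\{U=0\}$, and the other sections lie in $\{T=0\}$. Near a singular point of a fibre we may take $f=1$. Near a smooth point we may take $I=(z)$ and $\phi=1/z$, so that (2) becomes $zT=fU$.

Suppose that $f=1$, that $C$ is a plane curve $yP-xQ=0$, and that $I=(x,y)$. We may take $\phi(x)=P$ and $\phi(y)=Q$, since on no fibre is this multiplication by a regular function. The chart $U=1$ is then
$$xT=P,\qquad yT=Q.\tag{3}$$

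**Lemma 1.** *The stabilization $C'\to S$ is a family, and $Rc_*\mathcal O_{C'}=\mathcal O_C$. There is a natural map $c^*\omega_{C/S}\to\omega_{C'/S}$ whose zero set is $c^{-1}(q\cap D)$.*

*Proof.* The map $I\otimes\mathcal O_{\mathbf P}(-1)\to\mathcal O_{\mathbf P}$ given by (2) is injective on every fibre over $S$. Hence it is injective, and its cokernel $\mathcal O_{C'}$ is $S$-flat. This resolution gives $Rc_*\mathcal O_{C'}=\mathcal O_C$. By duality $c_*\omega_{C'/S}\cong\omega_{C/S}$, which defines the natural map.

Dualizing the resolution shows that the fibres of $C'$ are Cohen–Macaulay of pure dimension one. After trivializing $\omega_{C/S}$, it also gives
$$0\to\mathcal O_{\mathbf P}(-2)\xrightarrow{\ T\cdot1-fU\phi\ }I^\vee\otimes\mathcal O_{\mathbf P}(-1)\to\omega_{C'/S}\to0.$$
Thus $H^0(\omega_{C'/S})\cong H^1(\mathcal O_{\mathbf P}(-2))$ is generated by the section equal to $1/U$ where $U\neq0$ and to $f\phi/T$ where $T\ne0$.

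If $f=1$, this section generates $\omega_{C'/S}$ on both charts, so the fibres are Gorenstein. In the smooth case $C'$ is a hypersurface. There the section is $z\phi/U=f\phi/T$, which vanishes exactly where $z=f=0$.

The section $p_{i+1}$ is cut out by one equation, so it lies in the smooth locus. The equation $zT=fU$ shows the same for the other sections. ∎

We will use two local computations.

**(a) At a marking.** Let $f$ be a fibre coordinate, $\epsilon=f(q)$ and $z=f-\epsilon$. The chart $U=1$ is $z(T-1)=\epsilon$. When $\epsilon=0$, a line carrying two markings is attached by a node. The smoothing parameter of this node is $\epsilon$.

**(b) At a node.** For $xy=x_0y_0$ and $q=(x_0,y_0)$, equations (3) give
$$(x-x_0)(T-1)=x_0,\qquad (y-y_0)T=-y_0.$$
When $x_0=y_0=0$, a marked line is inserted between the two branches. The two new nodes have smoothing parameters $x_0$ and $-y_0$.

## 3. The tower

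Let $W=\operatorname{Spec}\mathbb Z[a_1,a_2,a_3,a_4,a_6]$. Let $C_1\to W$ be the projective cubic
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,$$
marked by the point $p_1$ at infinity. The group $G$ of transformations
$$(x,y)\mapsto(u^2x+r,\ u^3y+u^2sx+t)$$
acts on $C_1\to W$. Write $G=N\rtimes\mathbb G_m$, where $N=\{u=1\}$. The functions $a_j,x,y$ have degrees $j,2,3$. The differential $\eta_1=dx/(2y+a_1x+a_3)$ generates $\omega_{C_1/W}$, is $N$-invariant, and has degree $-1$. The cuspidal cubics form the orbit $N(k)\cdot0$.

Put $Y_1=W$ and $Y_{i+1}=C_i$. Let $C_{i+1}\to Y_{i+1}$ be the stabilization of $C_i\times_{Y_i}C_i$ at the diagonal. The group $G$ acts on this tower, and each $Y_n$ is flat and projective over $W$.

For $\xi\in Y_n$, write $\xi_i$ for its image in $Y_i$. Thus $\xi$ consists of a cubic $\xi_1$ and $n-1$ *steps*. The $i$-th step stabilizes the fibre of $C_i$ over $\xi_i$ at the point $\xi_{i+1}$.

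By Lemma 1, $\eta_1$ induces $N$-invariant sections $\eta_i$ of $\omega_{C_i/Y_i}$, of degree $-1$. Put
$$L_i=\omega_{C_i/Y_i}(p_1+\dots+p_i).$$
Let $Z_i\subset C_i$ be the zero set of $\eta_i$ as a section of $L_i$. Then $Z_1=p_1$, and $Z_{i+1}$ is the union of $p_{i+1}$ and the preimage of $Z_i$.

Consider a $\mathbb G_m$-equivariant pullback of $C_i$ with an equivariant section $q$. Suppose that $q$ lies in an invariant affine open set $\operatorname{Spec}A$ disjoint from $Z_i$. By (1), $I^\vee/A$ is generated by $\eta_i^{-1}$, so we can choose $\phi$ of degree 1. The part of the stabilization over $\operatorname{Spec}A$ and outside $Z_{i+1}$ therefore has coordinate ring
$$A[T]/(aT-\phi(a):a\in I),\qquad\deg T=1.\tag{4}$$

**The curves $E_m$.** Let $E_1$ be the cubic $y^2=x^3$ over $k$. We define $E_{m+1}$ inductively as the stabilization of $E_m$ at its unique singular point $o$.

For this we check the following description. The complement of the markings in $E_m$ is $\operatorname{Spec}R_m$, where $R_m$ is a reduced, non-negatively graded ring with degree zero part $k$. Its normalization is $\prod_{j=1}^mk[t_j]$ with $\deg t_j=1$, and $o$ is the vertex.

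This holds for $R_1=k[t_1^2,t_1^3]$. In (4), $\phi$ has degree one, so on each branch it is a scalar multiple of $t_j$. Hence $\operatorname{Spec}R_{m+1}$ consists of the old branches and the $T$-axis, and these meet only at the vertex. It is Cohen–Macaulay, and it is generically reduced because the new marking is a smooth point. So it is reduced, which completes the induction.

The curve $E_m$ is the fibre of $C_m$ over a point $o_m\in Y_m$.

**All fibres.** Every geometric fibre of $C_i\to Y_i$ is the union of a connected *core* and disjoint *tails*, with the following properties.

- A tail is a nodal tree of smooth rational curves, attached by a node to a smooth unmarked point of the core. Each of its components has at least three nodes or markings.
- The markings on the core and the attaching points are called *distinguished points*. Every component of the core has one.
- The set $Z_i$ meets the fibre in the tails and the markings.
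- The core is a smooth curve, a nodal cycle of rational curves, or some $E_m$, according as the original cubic is smooth, nodal or cuspidal.

This follows by induction, using (a) and (b). A step at a point of $Z_i$ creates or changes a tail, and leaves the core and its distinguished points unchanged. A step at a smooth point outside $Z_i$ adds a distinguished point. A step at a singular point outside $Z_i$ stabilizes the core there, adding one component and one distinguished point.

For $\xi\in Y_n$, let the *level* $\operatorname{lev}\xi$ be the number of distinguished points of the fibre of $C_n$ over $\xi$. Thus
$$\operatorname{lev}\xi=1+\#\{i<n:\xi_{i+1}\notin Z_i\}.\tag{5}$$
Put $\operatorname{br}\xi=m$ if the core is $E_m$, and $\operatorname{br}\xi=0$ otherwise. Define the $G$-invariant set
$$Y_n^s=\{\xi\in Y_n:\ \operatorname{br}\xi\le4<\operatorname{lev}\xi\}.$$
We show in §5 that it is open.

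## 4. Smoothness and freeness

**Proposition 2.** *The scheme $Y_n$ is smooth over $\mathbb Z$ at every point with $\operatorname{br}\le4$.*

*Proof.* We first show that $Y_m$ is smooth at $o_m$ for $m\le4$. This is clear for $m=1$. For $m=2$, solve the Weierstrass equation for $a_6$.

Over the affine part of $Y_2$, translate the new section to the origin and use the translated coefficients $a_1,\dots,a_4$ as coordinates. The curve becomes
$$y(y+a_3)=x(x^2+a_2x+a_4-a_1y).$$
Apply (3) and eliminate $y=xT-a_3$. Near $o_3$, the scheme $Y_3=C_2$ is then given by
$$(xT-a_3)(T+a_1)=x^2+a_2x+a_4.\tag{6}$$
This can be solved for $a_4$, so $Y_3$ is smooth at $o_3$.

Now let $(x_1,T_1)$ be the tautological section of (6). The equation takes the form
$$(T-T_1)(P_0-a_3)-(x-x_1)(Q_0+a_2)=0,$$
where $P_0$ and $Q_0$ do not involve $a_2,a_3,a_4$. The two equations (3) can therefore be solved for $a_3$ and $a_2$. So $Y_4$ is smooth at $o_4$.

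For the general case, we may assume by $G$-invariance that $\xi_1=0$ if the cubic is cuspidal. To each singular point $z$ of a fibre we assign a model $F_z\to B_z$. For a node it is $\{xy=\epsilon\}\to\mathbb A^1_\epsilon$ at the origin. For the singular point of $E_m$ it is $C_m\to Y_m$ at $o_{m+1}$.

*Claim.* There is an étale neighbourhood $S$ of $\xi_i$ and a smooth morphism $S\to\prod_zB_z$ such that, étale locally at each singular point $z$ of the fibre over $\xi_i$, the family $C_i\times_{Y_i}S$ is the pullback of $F_z$. The product is taken over $\mathbb Z$.

For $i=1$, only the nodal case needs proof. A node has local equation $xy=\epsilon$ for some function $\epsilon$ on $S$. Since $C_1$ is smooth over $\mathbb Z$, the map $\epsilon:S\to\mathbb A^1$ is smooth at $\xi_1$.

For the inductive step, let $S'$ be a small étale neighbourhood of $q=\xi_{i+1}$ in $C_i\times_{Y_i}S$. There are three cases.

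- If $q$ is smooth and unmarked, then $S'\to S$ is smooth and no new singularity appears.
- If $q$ is a marking, then (a) produces one new node. Its parameter $\epsilon$ makes $S'\to S\times\mathbb A^1$ étale.
- If $q$ is singular, then $S'\to F_q\times\prod_{z\ne q}B_z$ is smooth. Over $q$, the new family is étale locally the pullback of the stabilization of $F_q\times_{B_q}F_q$ at the diagonal. For the model $C_m\to Y_m$, this is $C_{m+1}\to Y_{m+1}$ by definition. For a node, (b) gives two nodes whose parameters are coordinates on $F_q=\mathbb A^2$.

This proves the claim. When $\operatorname{br}\xi\le4$, each $B_z$ is smooth over $\mathbb Z$ at the relevant point, and the proposition follows. ∎

In characteristics 2 and 3 the cuspidal cubic has a non-reduced stabilizer, so we must treat stabilizers as group schemes.

**Proposition 3.** *The stabilizer group scheme $H\subset G_k$ of any $\xi\in Y_n^s$ is trivial.*

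*Proof.* Let $E^{(1)},\dots,E^{(m)}$ be the successive distinct cores arising from the steps of $\xi$. So $E^{(1)}$ is the cubic, and $E^{(j+1)}$ is the stabilization of $E^{(j)}$ at a singular point.

The other steps do not change a neighbourhood of the singular points of the core. By induction and functoriality, $H$ acts on each $E^{(j)}$, and the contraction of the final fibre onto $E^{(j)}$ is equivariant. Hence $H$ fixes, scheme-theoretically, the images of all markings. These images include the point at which $E^{(j)}$ is stabilized when $j<m$, and the distinguished points when $j=m$.

Let $g=(u,r,s,t)$ be a point of $H$ with values in any $k$-algebra.

Suppose $m=1$. Then $g$ fixes at least four distinct affine $k$-points of an irreducible cubic. They are not collinear, so the affine transformation $g$ is the identity.

Suppose $m\ge2$. Move the singular point of the cubic to the origin, so that $a_3=a_4=a_6=0$. In the cuspidal case arrange also that $a_1=a_2=0$. Since $g$ fixes the origin, $r=t=0$. By (6), the curve $E^{(2)}$ minus its two markings is
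$$x\,(h(T)-x)=0,\qquad h(T)=T^2+a_1T-a_2.$$
The coordinate $T$ corresponds to $\phi=y/x$, so $g^*T=uT+s$. If $g$ fixes two distinct values of $T$ in $k$, then $g=1$.

If $m=2$, this chart contains at least three distinguished points. Each value of $T$ is taken at most twice, so $g=1$.

If $m\ge3$, then $g$ fixes a singular point of $E^{(2)}$, and hence a root of $h$. In the nodal case $h$ has distinct roots. Since $g$ preserves the cubic, $h(uT+s)=u^2h(T)$. So $g$ also fixes the other root, and $g=1$.

In the cuspidal case the root is $0$, so $s=0$ and $g\in\mathbb G_m$. The core is $E_m$ with $m\le4$, and only $m$ of its points lie outside $\operatorname{Spec}R_m$. So some distinguished point lies in $\operatorname{Spec}R_m\setminus\{o\}$. As $\deg t_j=1$, the group $\mathbb G_m$ acts freely there. Hence $g=1$. ∎

## 5. The unstable locus and the quotient

Let $L$ be the tensor product of the pullbacks of $L_1,\dots,L_{n-1}$ to $Y_n$. It is naturally $G$-linearized.

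**Lemma 4.** *The line bundle $L$ is ample.*

*Proof.* First, $L_i$ is ample relative to $C_i\to Y_i$. It has positive degree on each component of a tail, because such a component has at least three nodes or markings. On each component of the core, the section $\eta_i$ is not identically zero and vanishes at a distinguished point.

Next we show that $\deg L_i|_\Gamma\ge0$ for every integral proper curve $\Gamma\subset C_{i,k}$. If $\Gamma\not\subset Z_i$, use the section $\eta_i$. If $\Gamma$ lies in a marking, the residue trivializes $L_i|_\Gamma$. If $\Gamma$ consists of nodes, the residue trivializes it up to sign, so its degree is zero.

In the remaining case $\Gamma\subset Z_i$, and some $\gamma\in\Gamma$ is a smooth unmarked point of a tail. Choose markings $p_a,p_b$ on this tail such that the chain joining them includes the component containing $\gamma$.

The fibres are connected of arithmetic genus one. So, locally on $Y_i$, there is a section of $L_i$ with residues $1$ at $p_a$, $-1$ at $p_b$ and $0$ at the other markings. It is unique up to a multiple of $\eta_i$. These local sections therefore glue on $\Gamma$. On the fibre through $\gamma$ we may take the differential supported on the chain, which has the form $dz/z$ on each of its components. It does not vanish at $\gamma$, so $\deg L_i|_\Gamma\ge0$.

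Now argue by induction, in additive notation. Suppose that $L'=L_1+\dots+L_{i-1}$ is ample on $Y_i$. Then $aL'+L_i$ is ample on $Y_{i+1}$ for $a\gg0$. Adding the nef class $(a-1)L_i$ shows that $L'+L_i$ is ample on every fibre over $W$. Since $W$ is affine, it is ample. ∎

Because $Y_n\to W$ is proper, every point $\xi$ has a limit $\xi^0=\lim_{u\to0}u\xi$. If $\xi_1=0$, it also has a limit $\xi^\infty=\lim_{u\to\infty}u\xi$.

**Lemma 5.**

1. *If $\xi$ is $\mathbb G_m$-fixed, a homogeneous section of $L^d$ that does not vanish at $\xi$ has degree $d(1-\operatorname{lev}\xi)$.*
2. *For every $\xi$, we have $\operatorname{br}\xi^0=\operatorname{lev}\xi^0=\operatorname{lev}\xi$.*
3. *If $\xi_1=0$, then $\operatorname{lev}\xi^\infty=\operatorname{br}\xi$.*

*Proof.* (1) If $\xi_{i+1}\notin Z_i$, the fibre of $L_i$ there is generated by $\eta_i$, of degree $-1$. If $\xi_{i+1}$ is a marking, the residue shows that $\mathbb G_m$ acts trivially on the fibre of $L_i$.

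The action is also trivial if $\xi_{i+1}$ lies on a tail. Indeed, $\mathbb G_m$ acts trivially on the tail, and $L_i$ restricts to its dualizing sheaf twisted by the markings and the attaching point. Now apply (5).

(2) Pull the families back along the extended orbit map $\mathbb A^1\to Y_n$. We obtain families $\mathcal C_i\to\mathbb A^1$ with equivariant sections $q_i$, where $q_i(1)=\xi_{i+1}$. We show inductively that $\mathcal C_i\setminus Z_i$ is the spectrum of a non-negatively graded ring with degree zero part $k$. For $i=1$ the ring is generated by $u,x,y$, so this holds.

If $q_i(1)\in Z_i$, the whole section lies in $Z_i$, and the ring does not change.

Otherwise the grading shows that the orbit of $q_i(1)$ converges to the vertex of $\mathcal C_i\setminus Z_i$. This vertex is the only fixed point outside $Z_i$, so it is the singular point $o$ of the central core. Thus $q_i$ avoids $Z_i$ and $q_i(0)=o$. Formula (4) continues the induction.

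So the steps of $\xi$ outside $Z_i$ become steps of $\xi^0$ at $o$, and the other steps stay in $Z_i$. This proves (2).

(3) Pull back instead to $\Sigma=\mathbb P^1\setminus\{0\}$. We show inductively that an invariant open subset of $\mathcal C_i\setminus Z_i$ is equivariantly isomorphic, over $\Sigma$, to a neighbourhood of $\{o\}\times\Sigma$ in $\operatorname{Spec}R_m\times\Sigma$. Here $m=\operatorname{br}\xi_i$. This is clear for $i=1$.

If $q_i(1)=o$, then $q_i$ is the constant section $o$, and (4) gives the assertion with $m+1$.

If $q_i(1)\ne o$, then $q_i$ is disjoint from the section $o$. For otherwise they would meet at $\infty$, so $q_i$ would lie in the invariant open subset. Then a point of $\operatorname{Spec}R_m\setminus\{o\}$ would have a limit as $u\to\infty$, which the grading forbids. So we may remove $q_i$ from the open subset and continue.

Thus $\operatorname{br}\xi^\infty=\operatorname{br}\xi$. Applying (2) to the fixed point $\xi^\infty$ gives (3). ∎

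To pass from $G$ to $\mathbb G_m$ we use two standard slices of $W$:
$$\begin{aligned}
V&=\{a_1=a_3=a_6=0\}&&\text{over }\Lambda=\mathbb Z[1/2],\\
V&=\{a_2=a_4=a_6=0\}&&\text{over }\Lambda=\mathbb Z[1/3].
\end{aligned}$$

**Lemma 6.** *In both cases the action map $N\times V\to W_\Lambda$ is finite and surjective, and $0$ is the only cuspidal point of $V$.*

*Proof.* Substituting $(x+r,\,y+sx+t)$ into $y^2=x^3$ gives
$$(a_1,a_2,a_3,a_4,a_6)=(2s,\ 3r-s^2,\ 2t,\ 3r^2-2st,\ r^3-t^2).$$
We claim that this lies in $V$ only when $r=s=t=0$. For the first slice this is immediate. For the second, $s\ne0$ would give $r=s^2/3$ and $2t=s^3/3$, and hence $4(r^3-t^2)=s^6/27\ne0$. So $s=0$, and then $r=t=0$.

The action map is thus a homogeneous map between affine 5-spaces with positive weights, and the preimage of the origin is the origin. It is finite by the graded Nakayama lemma, and surjective by dimension. ∎

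Put $Y_V=Y_n\times_WV$. Twist the linearization of $L^2$ by a power of the character $u$ of $G$, so that the $\mathbb G_m$-invariant sections of its $d$-th power are the sections of $L^{2d}$ of degree $-7d$. Call this linearized bundle $\mathcal L$.

**Proposition 7.** *The $\mathbb G_m$-semistable locus of $(Y_V,\mathcal L)$ is $Y_V^s:=Y_V\cap Y_n^s$.*

*Proof.* Fix $\xi\in Y_V$. Take any finite set of homogeneous sections generating some $L^d$, and consider those that do not vanish at $\xi$. One of least degree does not vanish at $\xi^0$. By Lemma 5, its degree is $d(1-\operatorname{lev}\xi)$.

If $\xi_1=0$, one of greatest degree does not vanish at $\xi^\infty$, so its degree is $d(1-\operatorname{br}\xi)$. If $\xi_1\ne0$, then $\operatorname{br}\xi=0$ by Lemma 6, and some function of positive degree on $V$ does not vanish at $\xi$.

Now consider all ratios $e/d$ such that some section of $L^d$ of degree $e$ does not vanish at $\xi$. Taking products of sections shows that these are exactly the rational numbers in
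$$[\,1-\operatorname{lev}\xi,\ 1-\operatorname{br}\xi\,]\ \text{ if }\xi_1=0,\qquad [\,1-\operatorname{lev}\xi,\ \infty)\ \text{ if }\xi_1\ne0.$$
This interval contains $-7/2$ exactly when $\operatorname{br}\xi\le4<\operatorname{lev}\xi$. ∎

**Proof of Theorem A.** The map $N\times Y_V\to Y_{n,\Lambda}$ is a base change of the map in Lemma 6, so it is finite and surjective. The preimage of $Y_n^s$ is $N\times Y_V^s$, which is open by Proposition 7. The two choices of $\Lambda$ cover $\operatorname{Spec}\mathbb Z$, so $Y_n^s$ is open.

Define
$$X_n=[Y_n^s/G].$$
By Proposition 3 this is an algebraic space of finite type over $\mathbb Z$. By Proposition 2 it is smooth. Its relative dimension is $5+(n-1)-4=n$. The bundle $\mathcal L$ descends to a line bundle $\mathcal A$ on $X_n$.

By Lemma 4 and Proposition 7, the scheme $Y_V^s$ has the GIT quotient
$$X_V=\operatorname{Proj}\bigoplus_{d\ge0}H^0(Y_V,\mathcal L^d)^{\mathbb G_m}.$$
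It is projective over $\Lambda$, because $\mathcal O(V)^{\mathbb G_m}=\Lambda$. The stabilizers are trivial, so $Y_V^s\to X_V$ is a $\mathbb G_m$-torsor. We obtain a morphism $X_V\to X_{n,\Lambda}$ along which $\mathcal A$ pulls back to an ample bundle.

This morphism is finite and surjective, since its base change to $Y^s_{n,\Lambda}$ is
$$G\times^{\mathbb G_m}Y_V^s=N\times Y_V^s\longrightarrow Y^s_{n,\Lambda}.$$

We now use two standard facts [SP] about an algebraic space of finite type over a noetherian ring that has a finite surjective cover by a proper scheme. Such a space is proper. If a line bundle on it has ample pullback to the cover, then the space is a scheme and the line bundle is ample.

It follows that $X_n$ is a proper scheme and that $\mathcal A$ is ample over both $\mathbb Z[1/2]$ and $\mathbb Z[1/3]$. Hence $X_n$ is projective over $\mathbb Z$.

For $n\ge5$, the open set where the cubic is smooth and $\operatorname{lev}=n$ lies in $Y_n^s$. It parametrizes smooth Weierstrass cubics with $n-1$ distinct affine points, so its quotient by $G$ is $\mathcal M_{1,n}$.

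Finally, each $Y_{i,k}$ is irreducible. This follows by induction, because $C_{i,k}\to Y_{i,k}$ is flat and its generic fibre is a smooth cubic. So $\mathcal M_{1,n}$ is dense in every fibre of $X_n$. ∎

## 6. Proof of Theorem B

**(1)** Work over $\mathbb C$. The pullback of $\omega_{X_n}$ to $Y_n^s$ is
$$\omega_W\otimes\bigotimes_{i<n}\omega_{C_i/Y_i}\otimes\det\operatorname{Lie}G.$$
Let $\sigma$ be the product of $da_1\wedge da_2\wedge da_3\wedge da_4\wedge da_6$, the sections $\eta_1,\dots,\eta_{n-1}$, and a generator of $\det\operatorname{Lie}G$. It is $N$-invariant, of degree
$$16-(n-1)-6=11-n.$$
Every $m$-canonical form on $X_n$ therefore pulls back to $F\sigma^m$, where $F$ is an $N$-invariant rational function of degree $m(n-11)$. The function $F$ is regular wherever $\sigma\ne0$ on $Y_n^s$.

Let $E$ be a smooth cubic. Consider the open subset of $E^{n-1}$ where at most one pair of the points $p_1,\dots,p_n$ coincides. For $n\ge6$ it is an open subset of the fibre of $Y_n^s\to W$, and $\sigma$ does not vanish on it. Its complement in $E^{n-1}$ has codimension two, so $F$ is constant on it. Hence $F$ comes from a rational function on $W$.

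The section $\sigma$ also does not vanish on $\{\operatorname{lev}=n\}\cap Y_n^s$. This open set is flat over $W$, and its image contains the complement of the cuspidal locus. That locus has codimension two, so $F$ is a polynomial on $W$.

Conversely, every $N$-invariant polynomial of degree $m(n-11)$ gives an $m$-canonical form. The ring $\mathbb C[W]^N=\mathbb C[c_4,c_6]$ is the graded ring of level one modular forms, which proves the formula. The Kodaira dimensions follow, using their additivity in products.

**(2)** Let $\mathcal E\to\mathcal M_{1,1}$ be the universal elliptic curve, and let $\mathbb V$ be its local system of first cohomology. Deligne's representation [D1] is
$$H^1_{\rm par}(\mathcal M_{1,1},\operatorname{Sym}^{n-1}\mathbb V).$$
It is a subrepresentation of $H^n(\mathcal E^{n-1})$, where $\mathcal E^{n-1}$ is the fibre power. By the Eichler–Shimura isomorphism, its Betti realization has Hodge types $(n,0)$ and $(0,n)$.

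The kernel of restriction to the dense open set $\mathcal M_{1,n}\subset\mathcal E^{n-1}$ involves only types $(p,q)$ with $p,q\ge1$. So the representation injects into the lowest weight part $W_nH^n(\mathcal M_{1,n})$. By [D2, Corollaire 3.2.17], this part is the image of $H^n(X_n)$. The restriction maps are Galois-equivariant, which proves (2).

**(3)** Lang's theorem gives
$$\#X_{11}(\mathbb F_p)=\#Y^s_{11}(\mathbb F_p)/\#G(\mathbb F_p).$$
Count the points over a given cubic one step at a time. Sort each step according to the marking, rational singular point, or component at which it is made. The number of choices is a polynomial in $p$, with one exception. A new distinguished point on a smooth core $E$ of current level $j$ can be chosen in $p+1-a_E-j$ ways, where $a_E$ is the trace of Frobenius.

There are $p^3$ cuspidal Weierstrass equations, and $(p^4-p^3)/2$ of each of the split and non-split nodal types. So the singular cubics contribute a rational function of $p$.

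An elliptic curve $E$ contributes $1/\#\operatorname{Aut}E$ times a fixed polynomial in $p$ and $a_E$. This polynomial is monic of degree 10 in $a_E$. By the Eichler–Selberg trace formula (see [Bi], [D1]), the sum $\sum_Ea_E^j/\#\operatorname{Aut}E$ is a polynomial in $p$ for $j\le9$, and a polynomial in $p$ minus $\tau(p)$ for $j=10$.

Hence $\#X_{11}(\mathbb F_p)+\tau(p)$ is a rational function of $p$ with rational coefficients. It takes integer values at all primes, so it is a polynomial. ∎
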